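\documentclass[10pt,letterpaper]{amsart}
\usepackage[letterpaper,margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Car}{Car}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\F}{\mathbf F}
\newcommand{\LL}{\mathbb L}
\newcommand{\m}{\mathfrak m}
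\newcommand{\one}{\mathbf 1}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\Art}{\mathrm{Art}_k}
\newcommand{\Disc}{\mathrm{Disc}_k}
\newcommand{\hotimes}{\mathbin{\widehat\otimes}}

\title{Formal intermediate Jacobians and $p$-adic Tate twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a smooth proper variety in characteristic $p$, we show that the formal completion of every cohomology group of a $p$-adic Tate twist has a coarse moduli space with respect to smooth formal families, and that this space is a finite dimensional formal Lie group. These groups extend the Artin--Mazur formal groups to all slopes. We also determine exactly when the formal completion is itself pro-representable. For motivic cohomology in characteristic $p$, this solves the representability problem for formal Chow groups studied by Bloch and Stienstra.
\end{abstract}
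\maketitle
\tableofcontents

\section{Introduction}

Fix a perfect field $k$ of characteristic $p>0$ and a smooth proper $k$-scheme $X$. The formal groups of Artin and Mazur \cite{AM} describe infinitesimal deformations of classes in $H^j(X,\mathbb G_m)$, and their Cartier modules see the crystalline slopes in $[0,1)$. Artin and Mazur asked for functors which play this role for the other slopes \cite[Qn.~(b)]{AM}. Following the work of Bloch \cite{Blo77} for $p>\dim X$, Devalapurkar and Mondal \cite{DM} identified the $p$-typical curves on $\Z_p(i+1)[i+1]$ with de Rham--Witt $i$-forms for all $p$. This produces the right modules, but it does not produce formal groups. For $i>0$ the functors are rarely representable, and $H^j(X,W\Omega^i)$ can have infinite dimension modulo $V$.

In this paper we find the formal groups. Let $\Art$ be the category of local Artinian $k$-algebras with residue field $k$. Let $\Disc$ be the category of rings $k[[t_1,\dots,t_r]]$, $r\ge0$, and local $k$-algebra maps. For $i,j\ge0$, $A\in\Art$ and $P\in\Disc$, put
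\[
C^i(A)\coloneqq\fib\bigl(\Z_p(i+1)(X_A)\to\Z_p(i+1)(X)\bigr)[i+1],\qquad C^i(P)\coloneqq\varprojlim_s C^i(P/\m^s),
\]
and let $\Phi^{i,j}\coloneqq H^j(C^i)$. Then $\Phi^{0,j}$ is the Artin--Mazur functor. The functor $\widehat{CH}{}^n\coloneqq\Phi^{n-1,n}$ is the formal completion of the Chow group $CH^n(X)$, taken in the motivic cohomology of Elmanto--Morrow \cite{EM}.

\begin{theorem}\label{mainA}
For all $i,j\ge0$, there is a finite dimensional formal Lie group $J^{i,j}$ and a natural surjective homomorphism
\[
\AJ\colon\Phi^{i,j}(P)\to J^{i,j}(P),\qquad P\in\Disc,
\]
with the following properties.
\begin{enumerate}
\item Let $B$ be a complete local noetherian $k$-algebra with residue field $k$. Every map of set valued functors $\Phi^{i,j}\to\Spf B$ on $\Disc$ factors uniquely through $\AJ$.
\item The Cartier module of $J^{i,j}$ is the quotient of
\[
\coker\bigl(d\colon H^j(X,W\Omega^{i-1})\to H^j(X,W\Omega^i)\bigr)
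\]
by its $V$-power torsion.
\item The largest $p$-divisible subgroup of $J^{i,j}$ has as its rational Cartier module the slope $[i,i+1)$ part of $H^{i+j}_{\mathrm{crys}}(X/W)[1/p]$, with Frobenius divided by $p^i$. The quotient by this subgroup is killed by a power of $p$, and its dimension is the domino number $T^{i,j}$ of Illusie--Raynaud.
\end{enumerate}
\end{theorem}

Property (1) determines $J^{i,j}$ with no reference to the de Rham--Witt complex: its coordinate ring is the ring of all functions on $\Phi^{i,j}$. We call $J^{n-1,n}$ the \emph{formal intermediate Jacobian} in codimension $n$. A family of codimension $n$ cycles over a smooth pointed variety $(T,t)$ gives a class in $\widehat{CH}{}^n(\widehat{\mathcal O}_{T,t})$, hence a map $\widehat T_t\to J^{n-1,n}$.

Our second result decides when the functor $\Phi^{i,j}$ is a formal group already.

\begin{theorem}\label{mainB}
The functor $\Phi^{i,j}$ on $\Art$ is pro-representable if and only if
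\begin{enumerate}
\item[(a)] $H^a(X,\Omega^b)=0$ for all $a\ge j$ and $b<i$, and
\item[(b)] $V$ is injective on $H^j(X,W\Omega^i)$.
\end{enumerate}
In that case, its reduced subgroup is $J^{i,j}$, and it is formally smooth if and only if $V$ is injective on $H^{j+1}(X,W\Omega^i)$.
\end{theorem}

For zero-cycles, both conditions can be read off from global differential forms.

\begin{corollary}\label{zero}
Let $X$ be geometrically connected of dimension $n\ge1$. Then $\widehat{CH}{}^n$ is pro-representable if and only if $H^0(X,\Omega^q)=0$ for all $q\ge2$ and $\dim_k H^0(X,\Omega^1)=\dim\mathrm{Alb}(X)$.
\end{corollary}

\begin{remark}
For a surface over a number field, Bloch \cite{Blo75} showed that the formal Chow group of zero-cycles is pro-representable exactly when $p_g=0$. See \cite{Sti83,Mac} for further results in characteristic zero. The extra condition in Corollary~\ref{zero} is needed: a classical Enriques surface in characteristic $2$ has $p_g=0$ and trivial Albanese variety, but carries a nonzero $1$-form \cite[II.7.3]{Ill}.

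In characteristic $p$, the closest earlier work is that of Stienstra \cite{Sti85}, who developed a Cartier--Dieudonn\'e theory for formal Chow groups. The idea of pairing Hodge--Witt classes with de Rham--Witt forms on the parameter ring goes back to him. These authors use the cohomology of $K$-sheaves, which on $\Art$ can differ from motivic cohomology. For recent work on $i=0$, see \cite{BO,LQ,MMY}.

One can of course attach formal groups to subquotients of Hodge--Witt cohomology by Cartier theory, as is done for dominoes in \cite{Zha}. The point of Theorem~\ref{mainA} is that one such group receives a map from $\Phi^{i,j}$ and solves a universal problem. This problem is a formal analogue of Murre's problem on algebraic representatives \cite{Mur}, which is also posed for smooth parameter spaces.
\end{remark}

\begin{remark}
Schr\"oer's Calabi--Yau threefolds \cite{Sch} have $b_3=0$ and $\Phi^{0,3}\simeq\widehat{\mathbb G}_a$. Ekedahl's duality \cite{Eke} gives $T^{1,2}=T^{0,3}=1$. Their formal intermediate Jacobian in codimension $2$ is therefore $\widehat{\mathbb G}_a$, although the third Betti number vanishes.
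\end{remark}

\begin{remark}
Theorem~\ref{mainA} has two limitations. First, we construct $\AJ$ on $\Disc$, and we do not claim that it extends to $\Art$ in general. Second, the base is a field. The latter cannot be avoided. For a K3 surface, the multiplicative part of $J^{1,1}$ has dimension $20$ in the ordinary case and $22$ in the supersingular case. In a family of formal Lie groups, this dimension can only drop under specialization.
\end{remark}

The proofs start from a description of formal families with any number of parameters. Let $I_p^r\coloneqq\N^r\setminus p\N^r$. For $m\in I_p^r$, choose an index $\nu(m)$ with $p\nmid m_{\nu(m)}$, and put $S_m\coloneqq\supp(m)\setminus\{\nu(m)\}$.

\begin{proposition}\label{introprop}
For a smooth $k$-algebra $R$, there is an isomorphism, natural in $R$,
\[
\prod_{m\in I_p^r}\ \bigoplus_{I\subseteq S_m}W\Omega_R^{i-|I|}\simeq\fib\Bigl(\varprojlim_s\Z_p(i+1)(R[t_1,\dots,t_r]/(t)^s)\to\Z_p(i+1)(R)\Bigr)[i+1].
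\]
\end{proposition}

For $r=1$ this is the smooth case of \cite[Thm.~1.1]{DM}. Similar decompositions along rays are known for the $K$-theory of polynomial rings (see \cite{HW}). We prove Proposition~\ref{introprop} in Section~\ref{sec2} by an explicit formula, which also controls nonlinear changes of the variables.

In Section~\ref{sec3} we construct $\AJ$ and show that no function on $\Phi^{i,j}$ can detect the summands with $I\ne\emptyset$. The reason is that a Frobenius pullback makes such a class both divisible by a high power of $p$ and zero to high order. The two effects multiply, so a function changes by less than a Frobenius pullback allows.

In Section~\ref{sec4} we resolve Artinian rings by power series rings. We also turn each Hodge class violating condition (a) into a nonzero element of $\Phi^{i,j}(A)$ which dies under an injective map of Artinian rings. The main results are deduced in Section~\ref{sec5}.

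\subsection*{Conventions:} We write $W=W(k)$, and $\m$ for the maximal ideal of a local ring. Limits of complexes are derived. The twists $\Z_p(n)$ of \cite{BMS} are extended to all $\F_p$-algebras by $p$-completed animation as in \cite[\S5]{AMMN}, and to schemes by Zariski descent. In particular, $\Z_p(n)/p$ commutes with sifted colimits of animated rings.

Formal Lie groups are commutative and finite dimensional. We use the following facts from Cartier theory \cite[Ch.~IV]{Zin}.
\begin{itemize}
\item The module of $p$-typical curves $G\mapsto\Car(G)$ identifies formal Lie groups with $W$-modules with the usual operators $F,V$, such that $V$ is injective with finite dimensional cokernel and the module is $V$-adically complete and separated.
\item Any structure equations $F\gamma_a=\sum_{u,b}V^u[c_{uab}]\gamma_b$, with $c_{uab}\in k$, on finitely many generators define such a module.
\item Let $\widehat W(A)$ be the Witt vectors of finite support with entries in $\m_A$. There is a natural $W$-balanced pairing $\Car(G)\times\widehat W(A)\to G(A)$ with
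\begin{equation}\label{cartier}
(\gamma,[f])=\gamma(f),\qquad(\gamma,Va)=(F\gamma,a),\qquad(\gamma,Fa)=(V\gamma,a).
\end{equation}
\end{itemize}
Since $(V^u\gamma)(t^m)=\gamma(t^{p^um})$, successive approximation shows that
\begin{equation}\label{Gprod}
\prod_{m\in I_p^r}\Car(G)\to G(k[[t_1,\dots,t_r]]),\qquad(\gamma_m)\mapsto\sum_m\gamma_m(t^m),
\end{equation}
is an isomorphism of topological groups.

\section{Tate twists of power series rings}\label{sec2}

In this section, $R$ is a smooth $k$-algebra and $P=k[[t_1,\dots,t_r]]$. We compute the relative Tate twists of $R[[t]]$ by decomposing de Rham--Witt forms according to their weight.

\begin{notation}
Let $\widehat E(R,P)\coloneqq\varprojlim_{c,s}W_c\Omega^*_{R\otimes P/\m^s}$, with the inverse limit topology. It is functorial in $R$ and $P$, and has continuous operators $F,V,d$.

The complex $W_c\Omega^*_{R[t]}$ is graded by weights $w\in p^{1-c}\N^r$. Here $[t^w]$ has weight $w$, the operator $d$ preserves weights, $F$ multiplies them by $p$, and $V$ divides them by $p$. Let $E_{c,w}$ be the part of weight $w$, and let $E_w\coloneqq\varprojlim_cE_{c,w}$. For $w\in\N^r$ and $I\subseteq\supp(w)$, we have the regular form
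\[
\omega_{w,I}\coloneqq[t^w]\prod_{\nu\in I}d\log[t_\nu]\in E_w,
\]
which satisfies $F\omega_{w,I}=\omega_{pw,I}$. For $m\in I_p^r$, put $E'_m\coloneqq\sum_{I\subseteq S_m}W\Omega^*_R\cdot\omega_{m,I}$.
\end{notation}

\begin{lemma}\label{weights}
The following hold.
\begin{enumerate}
\item $\widehat E(R,P)=\prod_{w\in\N[1/p]^r}E_w$ as topological groups.
\item For $w\in\N^r$, the $W_c\Omega^*_R$-module $E_{c,w}$ is free on the forms $\omega_{w,I}$, $I\subseteq\supp(w)$.
\item For $m\in I_p^r$, the map $(y,z)\mapsto y+dz$ is a bijection $E'_m\oplus E'_m\to E_m$. The same holds at each finite level $c$.
\item For $u\ge0$, the operator $F^u$ maps $E_{m/p^u}$ bijectively onto $p^uE'_m\oplus dE'_m$. In particular, $E_{m/p^u}=V^uE'_m\oplus dV^uE'_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $W_c\Omega^*_{R[t]}\to W_c\Omega^*_{R[t]/(t)^s}$ is the differential ideal generated by $W_c((t)^s)$, so it lies in total weight at least $s/p^{c-1}$. It contains all forms of large weight, because $W_c\Omega^*_{R[t]}$ is finite over the $W_c(R)$-algebra generated by the $[t_\nu]$. This gives (1).

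For a polynomial ring $R$, part (2) is read off from the description by integral forms \cite[I.2.5]{Ill}. The general case follows by \'etale base change \cite[I.1.14]{Ill}; compare \cite[Thm.~B]{HM}.

For (3), note that $E_m=E'_m\oplus E'_m\,d\log[t_{\nu(m)}]$. The component of $d|_{E'_m}$ in the second summand is multiplication by the unit $\pm m_{\nu(m)}$.

Finally, the de Rham--Witt complex of $R[t]$ is saturated: it is $p$-torsion free, and $F^u$ is injective with image $d^{-1}(p^uW\Omega^*)$ \cite{BLM}. Taking the part of weight $m$ and using (3), we obtain (4).
\end{proof}

Let $K^i(R,P)$ denote the right hand side of Proposition~\ref{introprop}.

\begin{lemma}\label{oneminusF}
There are natural isomorphisms
\begin{align*}
K^i(R,P)&\simeq\fib\bigl(\Z_p(i+1)(R[[t]])\to\Z_p(i+1)(R)\bigr)[i+1]\\
&\simeq\fib\Bigl(1-F\colon\prod_{w\ne0}E_w^{i+1}\to\prod_{w\ne0}E_w^{i+1}\Bigr).
\end{align*}
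\end{lemma}

\begin{proof}
Put $n=i+1$, $S=R[[t]]$ and $\mathfrak a_s=(t_1^s,\dots,t_r^s)$. The ring $S$ is regular and $F$-finite, so $\LL_S=\Omega^1_S$ is finite projective. The pro-system $\LL_{(S/\mathfrak a_s)/S}=\mathfrak a_s/\mathfrak a_s^2[1]$ is zero. Hence $\varprojlim_s\LL\Omega^q_{S/\mathfrak a_s}\simeq\Omega^q_S$ for all $q$. By the fiber sequence
\begin{equation}\label{modp}
(\Z_p(n)/p)[n]\to Z_1\LL\Omega^n\xrightarrow{\mathrm{can}-C}\LL\Omega^n
\end{equation}
and the animated Cartier isomorphism \cite[\S\S2--3]{DM}, the functor $\Z_p(n)/p$ is a finite extension of shifts of the functors $\LL\Omega^q$. This proves the first isomorphism modulo $p$, and both sides are $p$-complete.

By \cite[\S8]{BMS} and Popescu's theorem, $(\Z_p(n)(S)/p^c)[n]\simeq R\Gamma_{\mathrm{\acute et}}(S,W_c\Omega^n_{\log})$. The pro-sheaf $W_\bullet\Omega^n_{\log}$ is the kernel of the surjective endomorphism $1-F$ of $W_\bullet\Omega^n$ (\cite[I.5.7.2]{Ill}, \cite[\S4]{Mor}). So $\Z_p(n)(S)[n]$ is the fiber of $1-F$ on $W\Omega^n_S$. Since $S$ is noetherian, $F$-finite and $(t)$-complete, $W\Omega^*_S=\widehat E(R,P)$ \cite[\S2]{Mor}. The part of weight zero is $W\Omega_R^*$, and removing it gives the second isomorphism.
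\end{proof}

\begin{construction}[A primitive for logarithmic forms]\label{theta}
For $y\in\widehat E(R,P)$ such that $F^udy\to0$, put
\[
\theta(y)\coloneqq\sum_{u\ge1}dV^uy+\sum_{u\ge0}F^udy.
\]
This is natural in $R$ and $P$. The relations $FdV=d$ and $Vd=p\,dV$ give
\begin{equation}\label{thetarel}
F\theta(y)=\theta(y),\qquad\theta(Vy)=\theta(y),\qquad\theta(dy)=0.
\end{equation}
\end{construction}

The next statement is a precise form of Proposition~\ref{introprop}.

\begin{proposition}\label{local}
The complex $K^i(R,P)$ is concentrated in degree $0$. The map $(y_m)\mapsto\sum_m\theta(y_m)$ is an isomorphism from the degree $i$ part of $\prod_{m\in I_p^r}E'_m$ onto $K^i(R,P)$.
\end{proposition}

\begin{proof}
Each nonzero weight is uniquely of the form $p^um$ with $u\in\Z$ and $m\in I_p^r$. So it suffices to study $1-F$ on $\prod_{u\in\Z}E_{p^um}$ for a fixed $m$. In the equations $x_u-Fx_{u-1}=z_u$, the unknowns with $u>0$ are uniquely determined by the others. The kernel and cokernel are therefore $\varprojlim$ and $\varprojlim^1$ of the tower
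\[
\cdots\xrightarrow{F}E_{m/p^2}\xrightarrow{F}E_{m/p}\xrightarrow{F}E_m.
\]
By Lemma~\ref{weights}, this is the tower of submodules $p^uE'_m\oplus dE'_m$ of $E_m$. As $E'_m$ is $p$-adically complete and separated, the $\varprojlim^1$ vanishes and the limit is $dE'_m$. For $y\in E'_m$, the fixed element whose component of weight $m$ is $dy$ is $\theta(y)$.
\end{proof}

\section{The Abel--Jacobi map and its kernel}\label{sec3}

In this section we fix $i$ and $j$, and write $\Phi=\Phi^{i,j}$ and $M^b=H^j(X,W\Omega^b)$. We first recall the finiteness theorem of Illusie--Raynaud (\cite[Ch.~I and Thm.~II.2.2]{IR}; see \cite[\S2]{Zha} for a summary).

The module $M^b$ is complete and separated for the filtration by the submodules $V^cM^b+dV^cM^{b-1}$, and these have finite colength. We give $M^b$ this topology. The kernels of the maps $M^b\to H^j(X,W_c\Omega^b)$ are open and have intersection zero, so they define the same topology by Chevalley's lemma. Further, there are $F$- and $V$-stable submodules
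\[
F^\infty B\coloneqq\bigcup_uF^udM^{i-1}\ \subseteq\ V^{-\infty}Z\coloneqq\bigcap_u\ker(dV^u)\ \subseteq\ M^i
\]
with the following properties.
\begin{itemize}
\item The \emph{core} $V^{-\infty}Z/F^\infty B$ is finitely generated over $W$, and $V$ is topologically nilpotent on it.
\item The modules $F^\infty B$ and $M^i/V^{-\infty}Z$ are killed by a power of $p$.
\item The module $M^i/V^{-\infty}Z$ is $V$-adically complete and separated. On it, $V$ is injective with cokernel of finite dimension $T^{i,j}$.
\end{itemize}

\begin{construction}[The group $J^{i,j}$]\label{consJ}
Let
\[
M_0\coloneqq\{x\in M^i\mid V^cx\in dM^{i-1}\text{ for some }c\}.
\]
Since $V^uF^udy=d(p^uy)$, this contains $F^\infty B$, and $M_0/F^\infty B$ is the $V$-power torsion of $M^i/F^\infty B$. By the properties above, the latter is the torsion submodule of the core. So we have an exact sequence
\begin{equation}\label{ext}
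0\to\text{core}/\text{torsion}\to M^i/M_0\to M^i/V^{-\infty}Z\to0.
\end{equation}
The outer terms are Cartier modules of formal Lie groups, hence so is the middle one. We define $J=J^{i,j}$ by $\Car(J)=M^i/M_0$.
\end{construction}

\begin{construction}[Pairing with forms on the parameter ring]
Call $\omega\in\widehat E(k,P)$ \emph{small} if $F^u\omega\to0$ and $F^ud\omega\to0$. Small forms are preserved by $F,V,d$ and by all maps in $\Disc$. Homogeneous forms of nonzero weight are small, and so is $[f]$ for $f\in\m$.

If $\omega$ is small of degree $b$, then $x\mapsto\theta(x\omega)$ is a map $W\Omega_R^{i-b}\to K^i(R,P)$, natural in $R$. By Proposition~\ref{local}, $C^i(P)$ is the \v Cech complex of $K^i(-,P)$ for a finite affine cover of $X$. We thus obtain classes
\[
\langle x,\omega\rangle\in\Phi(P),\qquad x\in M^{i-b}.
\]
This pairing is $W$-balanced and natural in $P$. By \eqref{thetarel} and the identity $V(y\,Fz)=V(y)z$,
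\begin{equation}\label{rel}
\langle x,V\omega\rangle=\langle Fx,\omega\rangle,\qquad\langle x,F\omega\rangle=\langle Vx,\omega\rangle,\qquad\langle x,d\omega\rangle=\pm\langle dx,\omega\rangle.
\end{equation}
We topologize $\Phi(P)$ by the kernels of its maps to the groups $H^j(X,W_c\Omega^{i+1}_{X\otimes P/\m^s})$. Equivalently, we may use its maps to the groups $H^j(X,E_{c,w})$. All maps in $\Disc$ act continuously.
\end{construction}

\begin{proposition}\label{global}
For $P=k[[t_1,\dots,t_r]]$, the map
\[
\prod_{m\in I_p^r}\ \bigoplus_{I\subseteq S_m}M^{i-|I|}\to\Phi(P),\qquad(x_{m,I})\mapsto\sum\langle x_{m,I},\omega_{m,I}\rangle,
\]
is an isomorphism of topological groups.
\end{proposition}

\begin{proof}
It is bijective by Proposition~\ref{local}, since products are exact. The image of $\theta(y_m)$ in $E_{c,p^um}$ depends only on $y_m$ at level $c+|u|$. Conversely, $y_m$ at level $c$ is recovered from the image $dy_m$ of $\theta(y_m)$ in $E_{c,m}$, by Lemma~\ref{weights}(3). Both statements are natural in $R$, so they pass to cohomology and identify the topologies.
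\end{proof}

\begin{lemma}\label{expand}
Let $P=k[[t_1,\dots,t_r]]$. For a nonzero weight $w$, let $m(w)$ be the element of $I_p^r$ lying in $p^{\Z}w$.
\begin{enumerate}
\item If $\omega$ is small, with homogeneous components $\omega^{(w)}$, then $\langle x,\omega\rangle=\sum_w\langle x,\omega^{(w)}\rangle$.
\item For $f\in\m$, there are operators $e_w$, each of the form $bF^u$ or $bV^u$ with $b\in W$, such that
\[
\langle x,[f]\rangle=\sum_w\langle e_wx,[t^{m(w)}]\rangle\qquad\text{and}\qquad\gamma(f)=\sum_w(e_w\gamma)(t^{m(w)})
\]
for all $x\in M^i$ and all $p$-typical curves $\gamma$ on formal Lie groups.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note first that $\omega^{(0)}=0$, since $F$ is bijective on $W$. Fix $c$ and $w$. The image of $\theta(x\omega)$ in $E_{c,w}$ is
\[
\sum_{1\le u<c}dV^u\bigl(x\,\omega^{(p^uw)}\bigr)+\sum_{u\ge0}\Bigl(F^udx\cdot(F^u\omega)^{(w)}\pm F^ux\cdot(F^ud\omega)^{(w)}\Bigr).
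\]
By smallness, the terms with large $u$ vanish, independently of the local section $x$. The displayed terms are exactly the images of the elements $\theta(x\omega^{(w')})$. This proves (1).

For (2), Lemma~\ref{weights} shows that $[f]^{(w)}$ is $V^u(b_w[t^m])$ if $w=m/p^u$, and $F^u(b_w[t^m])$ if $w=p^um$, for some $b_w\in W$. Let $e_w$ be $b_wF^u$ in the first case and $b_wV^u$ in the second. The first formula follows from (1) and \eqref{rel}.

The component of weight $m$ of $F^ud[f]$ is $b_{m/p^u}\,d[t^m]$. Hence $b_{m/p^u}\to0$ as $u\to\infty$. In $W(P/\m^s)$, we have $[t^m]=0$ for almost all $m$, and $F^u[t^m]=p^u[t^m]=0$ for large $u$. So $[f]=\sum_w[f]^{(w)}$ is a finite sum in $\widehat W(P/\m^s)$. The second formula now follows from \eqref{cartier}.
\end{proof}

\begin{proposition}\label{AJ}
Write $\gamma_x\in\Car(J)$ for the image of $x\in M^i$. The formula
\[
\AJ\Bigl(\sum_m\sum_{I\subseteq S_m}\langle x_{m,I},\omega_{m,I}\rangle\Bigr)\coloneqq\sum_m\gamma_{x_{m,\emptyset}}(t^m)
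\]
defines a surjective homomorphism $\Phi(P)\to J(P)$ which is natural in $P\in\Disc$. Its kernel is topologically generated by the classes $\langle x,\omega_{m,I}\rangle$ with $\emptyset\ne I\subseteq S_m$ and the classes $\langle x,[t^m]\rangle$ with $x\in M_0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{global} and \eqref{Gprod}, the map is continuous and surjective, with the stated kernel. We claim that
\begin{equation}\label{intrinsic}
\AJ\langle x,[f]\rangle=\gamma_x(f)\quad\text{for }f\in\m,\qquad\AJ\langle x,\omega\rangle=0\quad\text{for small }\omega\text{ of degree}>0.
\end{equation}
These formulas are compatible with all maps in $\Disc$, and the classes involved topologically generate $\Phi(P)$. So the claim implies naturality.

The first formula follows from Lemma~\ref{expand}(2). For the second, we may assume that $\omega$ is homogeneous, by Lemma~\ref{expand}(1). By Lemma~\ref{weights} with $R=k$, it equals $V^u\omega_1+dV^u\omega_2$ or $F^u\omega_1+F^ud\omega_2$, with $\omega_1,\omega_2\in E'_m$. By \eqref{rel}, the class $\langle x,\omega\rangle$ is accordingly
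\[
\langle F^ux,\omega_1\rangle\pm\langle F^udx,\omega_2\rangle\qquad\text{or}\qquad\langle V^ux,\omega_1\rangle\pm\langle dV^ux,\omega_2\rangle.
\]
The form $\omega_1$ has positive degree, so $\AJ$ kills the first term. In the second term, either $\omega_2$ has positive degree or the coefficient lies in $F^\infty B\subseteq M_0$.
\end{proof}

We now show that the kernel of $\AJ$ is invisible to functions.

\begin{definition}
A \emph{function} on $\Phi$ is a natural map of sets $h\colon\Phi(P)\to P$, $P\in\Disc$. A class $\eta\in\Phi(P)$ is \emph{null} if $h(\xi+\eta)=h(\xi)$ in $P\hotimes P'$ for every function $h$, every $P'\in\Disc$ and every $\xi\in\Phi(P')$.
\end{definition}

If $\eta$ is null, then the same identity holds for all $\xi\in\Phi(P\hotimes P')$, as one sees by restricting to the diagonal of $P\hotimes P$. It follows that the null classes form a subgroup functor of $\Phi$. Moreover, a class which becomes null in a finite free extension $P\subseteq P_1$ is null, since $P\hotimes P'\to P_1\hotimes P'$ is injective.

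\begin{lemma}\label{closed}
The subgroup of null classes is closed in $\Phi(P)$.
\end{lemma}

\begin{proof}
Any sum $\sum\langle x_{w,I},\omega_{w,I}\rangle$, over $0\ne w\in\N^r$ and $I\subseteq\supp(w)$, converges. Indeed, the term with $w=p^um$ equals $\langle V^ux_{w,I},\omega_{m,I}\rangle$. Let $U_N$ be the group of such sums in which each $w$ has a coordinate larger than $N$. By \eqref{rel},
\[
\langle V^cx,\omega_{m,I}\rangle=\langle x,F^c\omega_{m,I}\rangle\qquad\text{and}\qquad\langle dV^cx,\omega_{m,I}\rangle=\pm\langle x,F^cd\omega_{m,I}\rangle,
\]
and these classes lie in $U_N$ when $p^c>N$. So $U_N$ is open, by Proposition~\ref{global}.

Let $\eta\in U_N$. In each of its terms, choose $\nu$ with $w_\nu>N$, and replace one factor $[t_\nu^N]$ by $[s_\nu]$, where $s_\nu$ is a new variable. The remaining factor is still a regular form. This gives a class $\eta'\in\Phi(P[[s_1,\dots,s_r]])$ which maps to $\eta$ under $s_\nu\mapsto t_\nu^N$ and to $0$ under $s_\nu\mapsto0$. By naturality of $h$,
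\[
h(\xi+\eta)\equiv h(\xi)\pmod{t_1^N,\dots,t_r^N}
\]
for all $\xi\in\Phi(P\hotimes P')$. Letting $N$ grow, we see that a limit of null classes is null.
\end{proof}

\begin{proposition}\label{null}
Every class in the kernel of $\AJ$ is null.
\end{proposition}

\begin{proof}
We first show that $\eta=\langle x,\omega_{m,I}\rangle$ is null for every nonempty $I\subseteq\supp(m)$. Fix $h$, $\xi\in\Phi(P')$ and $\nu\in I$. Let $q$ be a power of $p$, and let $\varphi$ be the $P'$-linear endomorphism of $P\hotimes P'$ which raises each variable of $P$ to the power $q$. Then
\[
\varphi(\eta)=q^{|I|}\langle x,\omega_{qm,I}\rangle.
\]
Write $\omega_{qm,I}=[t_\nu^{q-1}]\,\omega'$, where $\omega'$ is a regular form, and put
\[
\eta'(s)\coloneqq\langle q^{|I|-1}x,[s]\,\omega'\rangle\in\Phi(P[[s]]).
\]
Thus $\eta'(0)=0$ and $\varphi(\eta)=q\,\eta'(t_\nu^{q-1})$. The power series
\[
h\bigl(\xi+\eta'(s_1)+\dots+\eta'(s_q)\bigr)\in(P\hotimes P')[[s_1,\dots,s_q]]
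\]
is symmetric in $s_1,\dots,s_q$. It is therefore a power series in the elementary symmetric polynomials, with constant term $h(\xi)$. On setting $s_1=\dots=s_q=s$, these polynomials become $\binom ql s^l$, which is zero for $0<l<q$. Hence $h(\xi+q\eta'(s))\equiv h(\xi)$ modulo $s^q$. Substituting $s=t_\nu^{q-1}$ gives
\[
\varphi\bigl(h(\xi+\eta)-h(\xi)\bigr)\equiv0\pmod{t_\nu^{q(q-1)}}.
\]
So $h(\xi+\eta)-h(\xi)$ is divisible by $t_\nu^{q-1}$. Since $q$ is arbitrary, $\eta$ is null.

In particular, $\langle dy,[t]\rangle=\pm\langle y,d[t]\rangle\in\Phi(k[[t]])$ is null for all $y\in M^{i-1}$. Now let $x\in M_0$, say $V^cx=dy$. The finite free map $t\mapsto t^{p^c}$ sends $\langle x,[t]\rangle$ to $\langle dy,[t]\rangle$. So $\langle x,[t]\rangle$ is null, and so are its images $\langle x,[t^m]\rangle$. We conclude by Proposition~\ref{AJ} and Lemma~\ref{closed}.
\end{proof}

\section{Tate twists over Artinian rings}\label{sec4}

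We now turn to $\Art$. The first step is to translate condition (a) of Theorem~\ref{mainB} into Hodge--Witt cohomology. We use the exact sequence
\begin{equation}\label{hodge}
0\to W\Omega^{b-1}/F\xrightarrow{dV}W\Omega^b/V\to\Omega^b\to0
\end{equation}
from \cite[I.3]{Ill} (see also \cite[\S2]{DM}), and the injectivity of $F$ and $V$ on $W\Omega^*$.

\begin{lemma}\label{dichotomy}
Exactly one of the following holds.
\begin{enumerate}
\item For all $a\ge j$ and $b<i$, both $H^a(X,W\Omega^b)$ and $H^a(X,\Omega^b)$ vanish.
\item For some $a\ge j$ and $b<i$, the map $H^a(X,W\Omega^b)\to H^a(X,\Omega^b)$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
If the Hodge--Witt groups in this range vanish, so do the Hodge groups, by \eqref{hodge}. Otherwise, among the nonzero groups $H^a(X,W\Omega^b)$ in this range, take $a$ maximal and then $b$ minimal. By \eqref{hodge}, $H^a(X,\Omega^b)=H^a(X,W\Omega^b)/V$. This is nonzero, since $H^a(X,W\Omega^b)$ is $V$-adically separated.
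\end{proof}

We treat the two cases in turn.

\begin{lemma}\label{resolve}
Every $A\in\Art$ has a simplicial resolution $P_\bullet\to A$ in $\Disc$. For any such resolution, $|C^i(P_\bullet)|\simeq C^i(A)$.
\end{lemma}

\begin{proof}
Andr\'e's step by step construction works with power series variables. Start with a surjection $P_0\to A$. At each stage, the cycles to be killed form an ideal in a noetherian ring. We adjoin one variable in the next degree for each of its finitely many generators, together with the degeneracies of these variables.

The augmented chain complex of $P_\bullet\to A$ is an exact complex of linearly compact $k$-vector spaces, so it has a continuous contraction. Hence $R\hotimes P_\bullet\to R\otimes A$ is a resolution for every smooth $R$. By Lemma~\ref{oneminusF} and compatibility with sifted colimits, the map
\[
|K^i(R,P_\bullet)|\to\fib\bigl(\Z_p(i+1)(R\otimes A)\to\Z_p(i+1)(R)\bigr)[i+1]
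\]
is an isomorphism modulo $p$. Its source is a complex of $p$-complete groups, hence derived $p$-complete. So the map is an isomorphism, and we conclude using a finite affine cover of $X$.
\end{proof}

\begin{proposition}\label{sequence}
Assume case (1) of Lemma~\ref{dichotomy}. For each $a\ge j$, there is a homomorphism of formal Lie groups $G''_a\to G'_a$ whose kernel $N_a$ is finite, such that there is a natural exact sequence
\[
0\to\coker\bigl(G''_j(A)\to G'_j(A)\bigr)\to\Phi^{i,j}(A)\to N_{j+1}(A)\to0,\qquad A\in\Art.
\]
The group $N_a$ is trivial if and only if $V$ is injective on $H^a(X,W\Omega^i)$. In that case one may take $G'_a=J^{i,a}$ and $G''_a=0$.
\end{proposition}

\begin{proof}
Fix $a\ge j$ and put $M=H^a(X,W\Omega^i)$. Since $H^a(X,W\Omega^{i-1})=0$, the results recalled in Section~\ref{sec3} show that $M$ is $V$-adically complete and separated, and that $M/VM$ and $M[V]$ are finite dimensional.

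Choose finitely many generators of $M$ modulo $V$, and write structure equations for them. These equations define a formal Lie group $G'_a$ with a surjection $\Car(G'_a)\to M$. The kernel is $V$-complete and has no $V$-torsion, and it has finite dimension modulo $V$. So it is $\Car(G''_a)$ for a formal Lie group $G''_a$. If $M[V]=0$, we can simply take $\Car(G_a')=M$.

By Proposition~\ref{global}, $\Phi^{i,a}(P)=\prod_mM$. Together with \eqref{Gprod}, this gives an exact sequence
\begin{equation}\label{twoterm}
0\to G''_a(P)\to G'_a(P)\to\Phi^{i,a}(P)\to0.
\end{equation}
Its second map is continuous. By Lemma~\ref{expand}(2) it sends $\gamma(f)$ to $\langle x,[f]\rangle$, where $x\in M$ is the image of $\gamma$. So \eqref{twoterm} is natural in $P$.

The kernel $N_a$ of $G''_a\to G'_a$ has no nonzero $k[[t]]$-points. Its reduced subgroup is thus trivial, and $N_a$ is finite. Its tangent space is the kernel of $\Car(G''_a)/V\to\Car(G'_a)/V$, which is $M[V]$.

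Now let $P_\bullet\to A$ be as in Lemma~\ref{resolve}. For a formal Lie group $G$ of dimension $g$, the simplicial set $G(P_\bullet)$ is $(\m_{P_\bullet})^{g}$, so it is a resolution of $G(A)$. By \eqref{twoterm}, for each $a\ge j$,
\[
|\Phi^{i,a}(P_\bullet)|\simeq\mathrm{cofib}\bigl(G''_a(A)\to G'_a(A)\bigr).
\]
Filter $C^i(P_\bullet)$ by its cohomological truncations. After realization, the terms with $a<j$ lie in cohomological degrees $<j$, and the term indexed by $a\ge j$ lies in degrees $a-1$ and $a$. Taking $H^j$ gives the exact sequence. It is natural in $A$, since maps of Artinian rings lift to the resolutions constructed in Lemma~\ref{resolve}, uniquely up to homotopy.
\end{proof}

For the second case we use the following test rings.

\begin{notation}\label{test}
Given $q\ge1$ and $e\ge0$, let $A_\Z$ be the quotient of $\Z[s_0,\dots,s_q,t_1,\dots,t_e]$ by the squares of all the variables and by the monomials $s_0s_1$, $s_0t_\nu$ and $s_1t_\nu$. Put $A=A_\Z\otimes k$. These rings are multigraded. Let $\one$ be the multidegree of the product of all the variables. Note that $(s_0)\cap(s_1)=0$ in $A$.
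\end{notation}

\begin{lemma}\label{class}
There is a class $y\in H_e(\LL\Omega^q_{A_\Z})_\one$ whose image $\bar y$ over $k$ satisfies $d\bar y\ne0$ in $H_e(\LL\Omega^{q+1}_A)_\one$.
\end{lemma}

\begin{proof}
Multiplying by $ds_2\cdots ds_q$ and using the K\"unneth formula, we reduce to $q=1$. The squares of the variables do not affect multidegrees $\le\one$. So we may replace $A_\Z$ by the square zero extension $A'=B\oplus\Z s_0\oplus\Z s_1$ of $B=\Z[t_1,\dots,t_e]$.

Put $T=\Z\otimes^{\LL}_B\Z$, and let $S$ be the derived symmetric algebra of $\Z s_0\oplus\Z s_1$ over $B$. In bidegrees $\le(1,1)$ with respect to $s_0,s_1$, the ring $A'$ is obtained from $S$ by killing $S_{(1,1)}=T$. In bidegree $(1,1)$ we have
\[
\LL_B\otimes_BA'=0,\qquad\LL_{S/B}\otimes_SA'=T\oplus T,\qquad\LL_{A'/S}=T[1].
\]
The connecting map $T\to T\oplus T$ is the diagonal, by the Leibniz rule. Hence $(\LL_{A'})_{(1,1)}\simeq T$. By the Koszul resolution, $(\LL_{A_\Z})_\one\simeq\Z[e]$.

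Let $y$ be a generator, so that $\bar y\ne0$. On a graded resolution, contraction $\iota$ with the Euler derivation for the $s_0$-degree satisfies $\iota d+d\iota=1$ in multidegree $\one$. We have $\iota\bar y=0$, because $A$ is discrete and $A_\one=0$. Therefore $\iota d\bar y=\bar y\ne0$.
\end{proof}

\begin{proposition}\label{obstruction}
Assume case (2) of Lemma~\ref{dichotomy}. Let $A$ be the ring of Notation~\ref{test} with $q=i-b$ and $e=a-j$. Then the map
\[
\Phi^{i,j}(A)\to\Phi^{i,j}(A/s_0)\times\Phi^{i,j}(A/s_1)
\]
is not injective.
\end{proposition}

\begin{proof}
The monomials of positive degree in $A_\Z$ form a commutative semigroup with zero. Its cotriple resolution over pointed sets gives a multigraded polynomial resolution of $A_\Z$, whose structure maps send variables to monomials or to zero. Let $\ell=q+e+1$, and let $Q_\bullet$ be the simplicial subring generated by the variables of total degree $\le\ell$. Each term of $Q_\bullet$ has finitely many variables, and $(\Omega^q_{Q_\bullet})_\one$ computes $(\LL\Omega^q_{A_\Z})_\one$. Completing $Q_\bullet\otimes k$ gives a simplicial object $P_\bullet$ of $\Disc$ which maps to $A$.

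Since the structure maps are monomial, sending each variable $z$ to $[z]$ defines a simplicial map $\Omega^*_{Q_\bullet}\to\widehat E(k,P_\bullet)$. So $x\otimes\omega\mapsto\theta(x\omega)$ induces a map
\begin{equation}\label{build}
R\Gamma(X,W\Omega^b)\otimes^{\LL}_\Z(\LL\Omega^q_{A_\Z})_\one\to|C^i(P_\bullet)|\to C^i(A).
\end{equation}
Choose $x\in H^a(X,W\Omega^b)$ with nonzero image $\bar x\in H^a(X,\Omega^b)$, and $y$ as in Lemma~\ref{class}. Let $\xi\in\Phi^{i,j}(A)$ be the image of $x\otimes y$.

The map $P_\bullet\to A/s_0$ factors through the simplicial power series ring obtained by killing all variables of positive $s_0$-degree. Forms of multidegree $\one$ vanish in this ring. So $\xi$ dies over $A/s_0$, and likewise over $A/s_1$.

It remains to see that $\xi\ne0$. By \eqref{modp}, there is a natural map $\Z_p(i+1)[i+1]\to\LL\Omega^{i+1}$. On regular rings it is induced by $W\Omega^{i+1}\to\Omega^{i+1}$. Projecting to a K\"unneth summand and to multidegree $\one$, we get
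\begin{equation}\label{detect}
C^i(A)\to R\Gamma(X,\Omega^b)\otimes_k(\LL\Omega^{q+1}_A)_\one.
\end{equation}
This map is natural in multigraded Artinian rings. The map $P_\bullet\to A$ factors through the quotient of $Q_\bullet\otimes k$ by its part of total degree $>\ell$. In multidegree $\one$, the derived forms on this quotient are the ordinary forms on $Q_\bullet\otimes k$. We may therefore compute the composite of \eqref{build} and \eqref{detect} termwise, with ordinary forms.

For $\omega$ of multidegree $\one$, the part of multidegree $\one$ of $\theta(x\omega)$ is $d(x\omega)$. Its image in the chosen K\"unneth summand is $\pm\bar x\otimes d\bar\omega$. Thus \eqref{detect} sends $\xi$ to $\pm\bar x\otimes d\bar y$, which is nonzero.
\end{proof}

\section{Proof of the main results}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{mainA}]
The group $J=J^{i,j}$ and the surjection $\AJ$ are given by Construction~\ref{consJ} and Proposition~\ref{AJ}. Part (2) holds by construction.

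For (1), let $\psi\colon\Phi^{i,j}\to\Spf B$ be a map. Each element of $B$ defines a function on $\Phi^{i,j}$. By Proposition~\ref{null}, $\psi$ is constant on the fibers of $\AJ$. So it factors uniquely through a natural map $J(P)\to(\Spf B)(P)$. Since the coordinate ring of $J$ belongs to $\Disc$, this is a morphism of formal schemes by the Yoneda lemma.

For (3), the sequence \eqref{ext} presents $J$ as an extension of a formal Lie group of dimension $T^{i,j}$, killed by a power of $p$, by a $p$-divisible one. The rational Cartier module of the latter is $H^j(X,W\Omega^i)[1/p]$. By \cite[II.3.5]{Ill}, this is the slope $[i,i+1)$ part of $H^{i+j}_{\mathrm{crys}}(X/W)[1/p]$, on which the crystalline Frobenius acts as $p^iF$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB}]
Suppose that (a) and (b) hold. Then we are in case (1) of Lemma~\ref{dichotomy}, and Proposition~\ref{sequence} gives exact sequences
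\[
0\to J^{i,j}(A)\to\Phi^{i,j}(A)\to N_{j+1}(A)\to0.
\]
The functor $N_{j+1}$ is represented by an Artinian ring. Lifting its universal point gives an isomorphism of set valued functors $\Phi^{i,j}\simeq J^{i,j}\times N_{j+1}$. So $\Phi^{i,j}$ is pro-representable, with reduced subgroup $J^{i,j}$. It is formally smooth exactly when $N_{j+1}$ is trivial, that is, when $V$ is injective on $H^{j+1}(X,W\Omega^i)$.

Conversely, suppose that $\Phi^{i,j}$ is pro-representable. Then it takes jointly injective maps of rings to jointly injective maps of sets. Proposition~\ref{obstruction} therefore excludes case (2) of Lemma~\ref{dichotomy}, which proves (a).

By Proposition~\ref{sequence}, we now have a homomorphism of formal groups $G'_j\to\Phi^{i,j}$. If $H$ is its kernel, then $G''_j(A)\to H(A)$ is surjective for all $A$. So $H$ is formally smooth, and $G''_j\to H$ is surjective on tangent spaces. The kernel $N_j$ of this map is thus formally smooth. Being finite, it is trivial, which proves (b).
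\end{proof}

\begin{proof}[Proof of Corollary~\ref{zero}]
We apply Theorem~\ref{mainB} with $(i,j)=(n-1,n)$. By Serre duality, (a) says that $H^0(X,\Omega^q)=0$ for $q\ge2$. Assume this, and put $M=H^n(X,W\Omega^{n-1})$.

By Lemma~\ref{dichotomy} and \eqref{hodge}, $M/VM=H^n(X,\Omega^{n-1})$, which is dual to $H^0(X,\Omega^1)$. Also, $\Car(J^{n-1,n})$ is the quotient of $M$ by a submodule of finite length. Hence
\[
\dim_k H^0(X,\Omega^1)-\dim_k M[V]=\dim J^{n-1,n}.
\]
We have $T^{n-1,n}=0$ by Ekedahl's duality $T^{i,j}=T^{n-i-2,n-j+2}$ \cite{Eke}. So $J^{n-1,n}$ is $p$-divisible, and its dimension is the sum of the slopes of $V$ on $M[1/p]$. By Poincar\'e duality, these are the nonzero slopes of $H^1_{\mathrm{crys}}(X/W)$. Their sum is $\dim\mathrm{Alb}(X)$. Thus (b) holds if and only if $\dim_k H^0(X,\Omega^1)=\dim\mathrm{Alb}(X)$.
\end{proof}

\end{document}
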